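\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\He}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title[Chernoff and Ingham on stratified groups]
{On theorems of Chernoff and Ingham\\ on stratified Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Heisenberg group, stratified group, sublaplacian, quasi-analyticity, Chernoff's theorem, Ingham's theorem, strong unique continuation.}
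\subjclass[2020]{Primary: 43A80. Secondary: 22E25, 26E10, 35B60, 35H20.}

\begin{document}

\begin{abstract}
We prove Chernoff's theorem for the sublaplacian, with no symmetry assumption, on the Heisenberg group and on every stratified group that is metabelian or of step at most four. We prove Ingham's theorem, for functions vanishing on an open set, on all stratified groups. We also show that Chernoff's theorem has no local form in this generality: a stratified group of step eight carries a nonzero harmonic function vanishing to infinite order at a point.
\end{abstract}
\maketitle

\section{Introduction}

A nonzero function on $\R$ whose Fourier transform decays exponentially is real analytic, so it cannot vanish on an interval. Slightly slower decay is compatible even with compact support. Ingham \cite{I} located the exact point at which one behaviour gives way to the other.

\begin{thm}[Ingham]\label{ingh}
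Let $\Theta\geq 0$ be a function on $[0,\infty)$ decreasing to zero, and let $a>0$. The estimate $|\widehat g(t)|\leq Ce^{-|t|\Theta(|t|)}$ holds for some nonzero continuous $g$ supported in $[-a,a]$ if and only if $\int_1^\infty\Theta(t)t^{-1}dt<\infty$.
\end{thm}

Versions of this theorem are known on $\R^n$ and in the central variable of step two groups \cite{BRS}, and on noncompact symmetric spaces \cite{BPR}. On the Heisenberg group $\He^n$ the Fourier transform is operator valued. Bagchi, Ganguly, Sarkar and Thangavelu \cite{BGST1} proposed to measure its decay against the Hermite operator $H(\lambda)=-\Delta+\lambda^2|x|^2$, through the condition
\begin{equation}\label{decayH}
\widehat f(\lambda)^*\widehat f(\lambda)\leq Ce^{-2\Theta(\sqrt{H(\lambda)})\sqrt{H(\lambda)}},\qquad\lambda\neq0.
\end{equation}
When $\int_1^\infty\Theta(t)t^{-1}dt=\infty$, their uniqueness theorem concerns functions that vanish near the origin and satisfy the symmetry condition
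\begin{equation}\label{sym}
f(z,t)=f\big((|z|^4+t^2)^{1/4}z/|z|,\,0\big).
\end{equation}
They conjectured that \eqref{sym} is superfluous. Ganguly and Thangavelu \cite{GT} removed it at the price of an extra factor $e^{-2|\lambda|\Theta(|\lambda|)}$ in \eqref{decayH}. Under \eqref{decayH} itself the following is known \cite{BGST2}.

\begin{thm}[Bagchi--Ganguly--Sarkar--Thangavelu]
For $\Theta$ as above, some nonzero $f\in C_c(\He^n)$ satisfies \eqref{decayH} if and only if $\int_1^\infty\Theta(t)t^{-1}dt<\infty$.
\end{thm}

The uniqueness statement in \cite{BGST2} also covers functions whose partial Fourier transforms in $t$ each vanish on an open subset of $\C^n$. The case of a function vanishing on an open subset of $\He^n$ is left open there.

We settle this case on every stratified group $G$. Let $\cL$ be a sublaplacian on $G$, and let $H(\pi)$ be its image under an irreducible unitary representation $\pi$. The analogue of \eqref{decayH} is
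\begin{equation}\label{decay}
\widehat f(\pi)^*\widehat f(\pi)\leq Ce^{-2\Theta(\sqrt{H(\pi)})\sqrt{H(\pi)}}.
\end{equation}
We call a smooth function \emph{flat} at a point if it vanishes there with all its derivatives. Recall that $G$ is \emph{metabelian} if $[G,G]$ is abelian. This holds for all groups of step at most three, and for the model filiform groups of every step.

\begin{thm}\label{ingh-G}
Let $G$ be a stratified group and let $\Theta\geq0$ be a function on $[0,\infty)$ decreasing to zero. Put $I=\int_1^\infty\Theta(t)t^{-1}dt$.
\begin{enumerate}
\item[(a)] If $I<\infty$, every neighbourhood of the identity supports a nonzero $f\in C_c^\infty(G)$ satisfying \eqref{decay} for all $\pi$.
\item[(b)] If $I=\infty$, a nonzero $f\in L^1(G)$ satisfying \eqref{decay} for almost every $\pi$ cannot vanish on a nonempty open set.
\item[(c)] In the situation of \textup{(b)}, suppose that $G$ is metabelian or of step at most four, and that $\Theta(t)\geq t^{-\beta}$ for some $0<\beta<1$ and all large $t$. Then $f$ is smooth, it is not flat at any point, and its zero set has measure zero.
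\end{enumerate}
\end{thm}

Uniqueness theorems of this kind rest on quasi-analyticity, and the model is the following result from \cite{Ch}.

\begin{thm}[Chernoff]
Suppose that $f\in C^\infty(\R^n)$, that $\Delta^mf\in L^2(\R^n)$ for all $m\geq0$, and that $\sum_{m\geq1}\|\Delta^mf\|_2^{-1/2m}=\infty$. If $f$ is flat at a point, then $f=0$.
\end{thm}

Exact analogues have been proved for several elliptic operators: on noncompact symmetric spaces \cite{GMT,Sa}, on compact Lie groups \cite{BP}, and for the special Hermite operators \cite{BGST2}. For the sublaplacian on $\He^n$ the statement appears in \cite{BGST1} under the assumption \eqref{sym}. The unrestricted statement is posed as an open problem in \cite{GT}, where it is proved for the full Laplacian and for functions vanishing on an open set. Part (a) of the next theorem contains the solution of this problem.

\begin{thm}\label{CH}
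Let $G$ be a stratified group. Suppose that $f\in C^\infty(G)$, that $\cL^mf\in L^2(G)$ for all $m\geq0$, and that
\begin{equation}\label{carl}
\sum_{m=1}^\infty\|\cL^mf\|_2^{-\frac1{2m}}=\infty.
\end{equation}
Then $f=0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $G$ is metabelian or of step at most four, and $f$ is flat at one point or vanishes on a set of positive measure.
\item[(b)] $G$ is arbitrary, and $f$ vanishes on a nonempty open set or is flat at all points of a coset of $[G,G]$.
\end{enumerate}
\end{thm}

Condition \eqref{carl} cannot be weakened, as the following theorem of Denjoy--Carleman type shows.

\begin{cor}\label{DCG}
Let $G$ be metabelian or of step at most four, and let $(M_m)$ be a positive log convex sequence. Consider the class of $f\in C^\infty(G)$ with $\|\cL^mf\|_2\leq C_f^{m+1}M_m$ for all $m\geq0$. This class contains no nonzero function that is flat at a point if and only if $\sum_{m\geq1}M_m^{-1/2m}=\infty$.
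\end{cor}

One would like to go further and replace the global norms in \eqref{carl} by norms on compact sets. This would imply strong unique continuation for the equation $\cL u=0$. Whether that property holds on every stratified group is an open question emphasised by Garofalo and Rotz \cite{GR}; see also \cite{Ga}. Bahouri's counterexamples \cite{Ba} involve a potential and do not decide it. We show that the answer is negative.

\begin{thm}\label{flat}
There are a metabelian stratified group $G$ of step eight, a sublaplacian $\cL$ on $G$, and a nonzero $U\in C^\infty(G)$ such that $\cL U=0$ on $G$ and $U$ is flat at the identity.
\end{thm}

Thus Theorem \ref{CH}(a) holds on this group while its local form fails. We do not know whether Theorem \ref{CH}(a) extends to non-metabelian groups of step five or more. Theorem \ref{flat} shows that a proof valid for all stratified groups would have to use the global hypothesis.

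The paper is arranged as follows. Section 2 collects the known results that we use. In Section 3 we prove Theorem \ref{CH}. Its first step is a moment problem, an idea brought to this subject in \cite{BPR}. The main step moves flatness from a point to an abelian normal subgroup, one coordinate at a time, by means of a tunnelling estimate. Section 4 contains the proofs of Theorem \ref{ingh-G} and Corollary \ref{DCG}. Section 5, which is independent of the rest, is devoted to Theorem \ref{flat}.

\section{Preliminaries}

General references for this section are \cite{FR} and \cite{VSC}.

\subsection{Stratified groups and the Fourier transform}
A simply connected Lie group $G$ is stratified of step $r$ if its Lie algebra is $\g=\g_1\oplus\dots\oplus\g_r$, where $[\g_1,\g_k]=\g_{k+1}$, $\g_r\neq0$ and $\g_{r+1}=0$. The dilation $\delta_t$ acts on $\g_k$ as $t^k$, and $Q=\sum_k k\dim\g_k$. We regard elements of $\g$ as left invariant vector fields. Fix a basis $X_1,\dots,X_d$ of $\g_1$, declare it orthonormal, and put
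$$\nabla=(X_1,\dots,X_d),\qquad\cL=-\sum_{j=1}^dX_j^2.$$
Throughout, $D$ denotes a left invariant differential operator, possibly of order zero. A smooth function $f$ is flat at $x$ exactly when $Df(x)=0$ for all $D$.

Let $|x|$ be the Carnot--Carath\'eodory distance from the identity $e$ to $x$, and let $B(x,a)=\{y:|x^{-1}y|<a\}$. Then $|x^{-1}|=|x|$, $|xy|\leq|x|+|y|$ and $|\delta_tx|=t|x|$. Integration along horizontal curves gives
\begin{equation}\label{transl}
\|g(\cdot\,y)-g\|_2\leq|y|\,\|\nabla g\|_2\qquad(g,\nabla g\in L^2(G),\ y\in G).
\end{equation}

For $f\in L^1(G)$ we set $\widehat f(\pi)=\int_Gf(x)\pi(x)dx$. With $f*g(x)=\int_G f(xy^{-1})g(y)dy$ we have $\widehat{f*g}=\widehat f\,\widehat g$. The Plancherel formula reads $\|f\|_2^2=\int\|\widehat f(\pi)\|_{HS}^2d\mu(\pi)$ for $f\in L^1\cap L^2$, and ``almost every $\pi$'' refers to $\mu$. The operator $H(\pi)$ is the self adjoint closure of $d\pi(\cL)$. For the Schr\"odinger representations of $\He^n$ it is $H(\lambda)$.

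\subsection{The sublaplacian and its functional calculus}
The operator $\cL$ is essentially self adjoint on $C_c^\infty(G)$, and its kernel in $L^2(G)$ is trivial. Let $E$ be the spectral measure of $\sqrt\cL$. Put
$$\cD=\{f:\cL^mf\in L^2(G)\text{ for all }m\geq0\},\qquad PW_R=E([0,R])L^2(G)\subset\cD.$$
Members of $PW_R$ are called band limited. By H\"ormander's subelliptic estimates \cite{Ho} and Sobolev's inequality, $\cD\subset C^\infty(G)$, and for every $D$ there are $C$ and $k$ such that
\begin{equation}\label{sob}
|Dh(x)|\leq C\sum_{l=0}^k\|\cL^lh\|_{L^2(B(x,1))}\qquad(h\in\cD,\ x\in G).
\end{equation}
In particular $Dh$ is bounded. By the Riesz representation theorem, for each $D$ and $x$ there is $g_{D,x}\in L^2(G)$ with
\begin{equation}\label{riesz}
Dh(x)=\langle(1+\cL)^kh,\,g_{D,x}\rangle\qquad(h\in\cD).
\end{equation}

Let $\varphi$ be an even Schwartz function on $\R$. By Hulanicki's theorem \cite{Hu}, $\varphi(\sqrt\cL)f=f*K_\varphi$ for a Schwartz function $K_\varphi$, and $\widehat{K_\varphi}(\pi)=\varphi(\sqrt{H(\pi)})$. In particular $\int_GK_\varphi=\varphi(0)$. The kernel of $\varphi(\varepsilon\,\cdot)$ is $\varepsilon^{-Q}K_\varphi\circ\delta_{1/\varepsilon}$. Finite propagation speed for the wave equation \cite{Me} gives
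\begin{equation}\label{speed}
\supp\widehat\varphi\subset[-a,a]\quad\Longrightarrow\quad\supp K_\varphi\subset\overline{B(e,a)}.
\end{equation}
Finally, by \cite[Proposition 3]{C1} and the Plancherel formula, there is $c_G>0$ such that for all bounded Borel functions $F$
\begin{equation}\label{planch}
\int\|F(\sqrt{H(\pi)})\|_{HS}^2\,d\mu(\pi)=c_G\int_0^\infty|F(t)|^2t^{Q-1}dt.
\end{equation}

\subsection{Two classical uniqueness theorems}
The first is the Denjoy--Carleman theorem \cite[Theorems 19.10 and 19.11]{Ru}.

\begin{thm}\label{DC}
Let $(N_j)$ be a positive log convex sequence with $N_0=1$. Let $C\{N_j\}$ be the class of $F\in C^\infty(\R)$ with $\|F^{(j)}\|_\infty\leq C_F^{j+1}N_j$ for all $j$. The following are equivalent: \textup{(i)} $\sum N_j^{-1/j}=\infty$; \textup{(ii)} $\sum N_{j-1}/N_j=\infty$; \textup{(iii)} no nonzero member of $C\{N_j\}$ is flat at a point; \textup{(iv)} no nonzero member has compact support.
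\end{thm}

The second is due to Bony \cite[Corollaire 4.1]{Bo}.

\begin{thm}\label{bony}
Let $Z_0,\dots,Z_d$ be real analytic vector fields on $\R^n$ generating a Lie algebra of full rank at every point. A solution of $\sum_jZ_j^2u=0$ that vanishes on a nonempty open set vanishes identically.
\end{thm}

\section{Chernoff's theorem on stratified groups}

\subsection{Reduction to band limited functions}

\begin{lem}\label{moment}
Let $f\in\cD$ satisfy \eqref{carl} and be flat at $x$. Then $E(B)f$ is flat at $x$ for every Borel set $B\subset[0,\infty)$.
\end{lem}

\begin{proof}
We may assume $\|f\|_2=1$. The numbers $N_j=\|\cL^{j/2}f\|_2$ are positive, and they form a log convex sequence by the Cauchy--Schwarz inequality. By \eqref{carl} and Theorem \ref{DC}, $\sum N_{j-1}/N_j=\infty$.

Fix $D$. By \eqref{riesz},
$$\nu(B)=DE(B)f(x)=\langle E(B)(1+\cL)^kf,\,g_{D,x}\rangle$$
is a complex measure on $[0,\infty)$, and
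$$\int t^j\,d|\nu|(t)\leq\|g_{D,x}\|_2\,\|\cL^{j/2}(1+\cL)^kf\|_2\leq CN_{j+2k}.$$
In the last step we used $N_l/N_{l+1}\leq N_0/N_1$. Hence $F(s)=\int\cos(st)\,d\nu(t)$ belongs to the class $C\{N_{j+2k}/N_{2k}\}$, which satisfies condition (ii) of Theorem \ref{DC}. The function $F$ is even, and $F^{(2m)}(0)=(-1)^mD\cL^mf(x)=0$. So $F=0$, and therefore $\nu=0$.
\end{proof}

In the next proposition we add variables in order to turn a band limited function into a solution of a homogeneous equation. This device is familiar from the study of sums of eigenfunctions \cite{JL}.

\begin{prop}\label{big}
Let $G$ be any stratified group and let $f\in PW_R$. If $f$ vanishes on a nonempty open set, or is flat at all points of $G'=[G,G]$, then $f=0$.
\end{prop}

\begin{proof}
Put
$$u(z,\cdot)=\cosh(z\sqrt\cL)f=\sum_{m\geq0}\frac{z^{2m}}{(2m)!}\cL^mf,\qquad z\in\R.$$
By \eqref{sob} the series converges locally uniformly with all derivatives, and $(\partial_z^2-\cL)u=0$. If $f$ vanishes on an open set $\Omega$, then $u$ vanishes on $\R\times\Omega$, and Theorem \ref{bony} gives $u=0$.

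Now let $f$ be flat on $G'$. Let $\widetilde Z_1,\dots,\widetilde Z_p$ be the \emph{right} invariant vector fields on $G$ given by a basis of $[\g,\g]$, and put $\Delta'=-\sum_i\widetilde Z_i^2$. On each coset $G'x$ this operator acts as an invariant Laplacian of $G'$. Its Poisson semigroup therefore has the form
$$e^{-y\sqrt{\Delta'}}h(x)=\int_{G'}h(nx)\,dp_y(n),\qquad y>0,$$
with probability measures $p_y$. Being an average of left translations, it commutes with $E$ and with every $D$. Hence
$$v(y,z,\cdot)=e^{-y\sqrt{\Delta'}}u(z,\cdot)$$
depends continuously on $(y,z)$ as an element of $PW_R$. So $v$ is continuous, and it solves
$$(\partial_y^2+\partial_z^2-\Delta'-\cL)v=0\qquad(y>0)$$
in the sense of distributions. The fields $X_j$ and $\widetilde Z_i$ together span every tangent space of $G$. The equation is thus elliptic with analytic coefficients, and $v$ is real analytic.

Since $Df$ is bounded and vanishes on $G'$,
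$$Dv(y,0,e)=\int_{G'}Df(n)\,dp_y(n)=0$$
for all $D$. Therefore $v(y,0,\cdot)=0$, and letting $y\to0$ gives $f=0$.
\end{proof}

\subsection{Fourier analysis along an abelian ideal}
Let $\fa$ be an abelian ideal of $\g$ with a basis $Y_1,\dots,Y_N$, where $Y_j\in\g_{w_j}$ and $w_1\geq\dots\geq w_N$. Put $A=\exp\fa$. For $\eta\in\fa^*$ and $x\in G$ write
$$\eta_j=\eta(Y_j),\qquad\|\eta\|=\max_j|\eta_j|^{1/w_j},\qquad\eta^x=\eta\circ\Ad(x).$$
Then $\eta^{xy}=(\eta^x)^y$, and $A$ acts trivially. The vector $\Ad(x)Y_j-Y_j$ is a combination of those $Y_i$ with $w_i>w_j$, and the coefficient of $Y_i$ is a polynomial in $x$, homogeneous of degree $w_i-w_j$. So, with $\eta'=(\eta_1,\dots,\eta_{j-1})$,
\begin{equation}\label{triang}
(\eta^x)_j=\eta_j+b_j(x,\eta'),\qquad|b_j(x,\eta')|\leq C|\eta'|(1+|x|)^{r-w_j},
\end{equation}
where $b_j$ is a polynomial and $b_j=0$ if $w_j=r$.

Write each element of $G$ uniquely as $\exp(Y)\sigma$, with $Y\in\fa$ and $\sigma$ in a smooth section of $A\backslash G$. Haar measure is then a product $dY\,d\sigma$. Let $\widetilde h(\eta,\sigma)$ be the Euclidean Fourier transform of $h$ in the variable $Y$. For a Borel set $F\subset\fa^*$, let $\Pi(F)$ be the projection that multiplies $\widetilde h$ by $1_F(\eta)$. Thus $\Pi$ is the spectral measure of the left translations by $A$:
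\begin{equation}\label{snag}
h(\exp(Y)\,\cdot)=\int e^{i\eta(Y)}\,d\Pi(\eta)h.
\end{equation}
It commutes with $E$ and with multiplication by left $A$-invariant functions. On the other hand, \emph{right} translation by $\exp Z$, $Z\in\fa$, multiplies $\widetilde h(\eta,\sigma)$ by $e^{i\eta^\sigma(Z)}$.

The next lemma is an estimate of Agmon type \cite{Ag}, in which $\|\eta^x\|^2$ plays the role of the potential.

\begin{lem}\label{agmon}
There are constants $C_0,c_0>0$ with the following property. Let $R,T>0$ and $\Lambda\geq2C_0R$, and let $F\subset\fa^*$ be a Borel set such that
\begin{equation}\label{barrier}
\|\eta^x\|\geq\Lambda\qquad\text{whenever }\eta\in F\text{ and }|x|\leq T+1.
\end{equation}
Then every $h\in\Pi(F)PW_R$ satisfies $\|h\|_{L^2(B(e,1))}\leq2e^{-c_0T\Lambda}\|h\|_2$.
\end{lem}

\begin{proof}
Let $\varrho(x)=\inf_{a\in A}|ax|$ and $U_t=\{\varrho<t\}=A\,B(e,t)$. The function $\varrho$ is left $A$-invariant and $1$-Lipschitz, so $|\nabla\varrho|\leq1$ almost everywhere. Put $C_0^2=4\sum_j|\exp Y_j|^2$.

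We first show that
\begin{equation}\label{poinc}
\Lambda\|g\|_2\leq C_0\|\nabla g\|_2
\end{equation}
whenever $g=\Pi(F)g$, $\nabla g\in L^2$, and $g$ vanishes outside $U_{T+1}$. For $|s|\leq2\Lambda^{-w_j}$ we have $|\exp sY_j|\leq2\Lambda^{-1}|\exp Y_j|$. So, with $d\eta$ suitably normalised, \eqref{transl} gives
$$\iint|e^{is(\eta^\sigma)_j}-1|^2\,|\widetilde g(\eta,\sigma)|^2\,d\eta\,d\sigma\leq4\Lambda^{-2}|\exp Y_j|^2\,\|\nabla g\|_2^2.$$
Average over these $s$ and sum over $j$. If $|\xi|\geq\Lambda^{w_j}$, the average of $|e^{is\xi}-1|^2$ equals $2-2\theta^{-1}\sin\theta$ with $\theta=2|\xi|\Lambda^{-w_j}\geq2$, so it is at least $1$. By \eqref{barrier}, for $\eta\in F$ and $\sigma\in U_{T+1}$ there is an index $j$ with $|(\eta^\sigma)_j|\geq\Lambda^{w_j}$. This proves \eqref{poinc}.

Now let
$$m(t)=\sup\{\|h\|_{L^2(U_t)}:h\in\Pi(F)PW_R,\ \|h\|_2\leq1\},\qquad\epsilon=2C_0/\Lambda.$$
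Suppose $t+\epsilon\leq T+1$. Choose a Lipschitz function $\chi$ of $\varrho$ with $0\leq\chi\leq1$ and $|\nabla\chi|\leq1/\epsilon$, equal to $1$ on $U_t$ and to $0$ outside $U_{t+\epsilon}$. If $h$ lies in the unit ball of $\Pi(F)PW_R$, then so does $R^{-2}\cL h$. Integration by parts therefore gives
$$\|\nabla(\chi h)\|_2^2=\operatorname{Re}\langle\cL h,\chi^2h\rangle+\||\nabla\chi|h\|_2^2\leq(R^2+\epsilon^{-2})\,m(t+\epsilon)^2.$$
Applying \eqref{poinc} to $g=\chi h$, we obtain
$$m(t)^2\leq C_0^2\Lambda^{-2}(R^2+\epsilon^{-2})\,m(t+\epsilon)^2\leq\tfrac12m(t+\epsilon)^2.$$
Iterating from $t=1$ gives $m(1)^2\leq2^{-\lfloor T/\epsilon\rfloor}$, which proves the lemma.
\end{proof}

Fix $f\in PW_R$, and for each $D$ define
$$\nu_D(F)=D\,\Pi(F)f(e).$$
By \eqref{riesz} this is a complex measure on $\fa^*\cong\R^N$. We apply Lemma \ref{agmon} to the functions $\cL^l\Pi(F)f$ and use \eqref{sob}. This shows that, under the hypotheses of that lemma,
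\begin{equation}\label{tail0}
|\nu_D(F)|\leq Ce^{-c_0T\Lambda},
\end{equation}
with $C$ independent of $F$, $T$ and $\Lambda$.

\subsection{Propagation of flatness}
From now on $\fa$ is one of the following abelian ideals:
\begin{enumerate}
\item[(I)] $G$ is metabelian and $\fa=[\g,\g]$;
\item[(II)] $r=4$ and $\fa=\R Y\oplus\g_3\oplus\g_4$, where $0\neq Y\in\g_2$.
\end{enumerate}
We do not claim that $\nu_D$ decays exponentially. What we show is that it does so in each variable, once the preceding variables have been localised.

\begin{lem}\label{tails}
Let $1\leq j\leq N$. Then $\R^{j-1}$ is a countable union of closed sets $K$ with the following property. For every $D$ there are $C,c>0$ such that $|\nu_D(F)|\leq Ce^{-cu}$ for all $u\geq0$ and all Borel sets
$$F\subset\{\eta:(\eta_1,\dots,\eta_{j-1})\in K,\ |\eta_j|\geq u\}.$$
\end{lem}

\begin{proof}
Since $\nu_D$ is finite, only large $u$ matter. By \eqref{tail0} it suffices to verify \eqref{barrier} with some $\Lambda\geq2C_0R$ and $T$ such that $T\Lambda\geq cu$.

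\emph{Case} (II). Let $K$ be a closed ball. If $w_j=4$, then $b_j=0$, and we take $\Lambda=u^{1/4}$ and $T=u$. If $w_j\in\{2,3\}$, take $T=c\,u^{1/(4-w_j)}$ with $c$ small. By \eqref{triang}, $|b_j(x,\eta')|\leq u/2$ for $\eta'\in K$ and $|x|\leq T+1$. So \eqref{barrier} holds with $\Lambda=(u/2)^{1/w_j}$. This is enough, because
\begin{equation}\label{expo}
\frac1{w_j}+\frac1{4-w_j}\geq1.
\end{equation}

\emph{Case} (I). Here the action of $G$ on $\fa^*$ factors through the vector group $G/A\cong\g_1$. The image $v\in\g_1$ of $x$ has Euclidean norm $|v|\leq|x|$, and we write $\eta^v$ and $b_j(v,\eta')$. By \eqref{triang}, $\g_1$ also acts on the vectors $\eta'\in\R^{j-1}$. Let $S(\eta')$ be the stabiliser of $\eta'$. We claim that $S(\eta')$ is a linear subspace, and that for each fixed $\eta'$, on any set of vectors $v$ for which $(\eta')^v$ stays bounded,
\begin{enumerate}
\item[$(\alpha_j)$] the distance from $v$ to $S(\eta')$ is bounded;
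\item[$(\beta_j)$] $|b_j(v,\eta')|/(1+|v|)$ is bounded.
\end{enumerate}
For $j=1$ the stabiliser is $\g_1$, and $(\alpha_1)$ is trivial. Suppose that $S(\eta')$ is a subspace and that $(\alpha_j)$ holds. For $s\in S(\eta')$ and $v'\in\g_1$, the identity $\eta^{s+v'}=(\eta^s)^{v'}$ gives
$$b_j(s+v',\eta')=b_j(s,\eta')+b_j(v',\eta').$$
In particular the restriction $\ell$ of $b_j(\cdot,\eta')$ to $S(\eta')$ is linear. Write $v=s+v'$ with $s\in S(\eta')$ and $v'\perp S(\eta')$. By $(\alpha_j)$ the component $v'$ is bounded, so $b_j(v,\eta')=\ell(s)+O(1)$. This gives $(\beta_j)$. Moreover $S(\eta',\eta_j)=\ker\ell$ is a subspace. If $(\eta^v)_j$ is bounded too, then $\ell(s)$ is bounded, and so is the distance from $v$ to $\ker\ell$. This is $(\alpha_{j+1})$, and the claim follows by induction.

Now fix $\Lambda=2C_0R$. For $n\geq1$, let $K_n$ be the set of $\eta'\in\R^{j-1}$ such that
$$|b_j(v,\eta')|\leq n(1+|v|)$$
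for all $v$ satisfying $|((\eta')^v)_i|<\Lambda^{w_i}$ for every $i<j$. These sets are closed, and they cover $\R^{j-1}$ by $(\beta_j)$. If $\eta'\in K_n$, $|\eta_j|\geq u$ and $\|\eta^x\|<\Lambda$, then
$$u\leq\Lambda^{w_j}+n(1+|x|).$$
Hence \eqref{barrier} holds with $T=u/(2n)$ when $u$ is large.
\end{proof}

\begin{prop}\label{propag}
Let $\fa$ be as in \textup{(I)} or \textup{(II)}. If $f\in PW_R$ is flat at $e$, then $f$ is flat at all points of $A$.
\end{prop}

\begin{proof}
Since $D$ commutes with left translations, \eqref{riesz} and \eqref{snag} give
\begin{equation}\label{FT}
D\,\Pi(F)f(\exp Y)=\int_Fe^{i\eta(Y)}\,d\nu_D(\eta),\qquad Y\in\fa.
\end{equation}
Taking $F$ bounded and differentiating at $Y=0$, we find
\begin{equation}\label{mult}
d\nu_{Y_jD}=i\eta_j\,d\nu_D.
\end{equation}

We prove by induction on $j$ that, for all $D$, the image of $\nu_D$ under the map $\eta\mapsto(\eta_1,\dots,\eta_j)$ is zero. For $j=0$ this says that $Df(e)=0$. Assume it for $j-1$. Let $B'$ be a Borel subset of one of the sets $K$ of Lemma \ref{tails}, and define a measure on $\R$ by
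$$\omega(B)=\nu_D(B'\times B\times\R^{N-j}).$$
By \eqref{mult} and the induction hypothesis,
$$\int(it)^m\,d\omega(t)=\nu_{Y_j^mD}(B'\times\R^{N-j+1})=0\qquad(m\geq0).$$
The total variation of a complex measure on a set is at most four times the supremum of its modulus on Borel subsets. So Lemma \ref{tails} gives $|\omega|(\{|t|\geq u\})\leq4Ce^{-cu}$. The Fourier transform of $\omega$ is thus holomorphic in a strip and flat at the origin, and hence $\omega=0$. By countable additivity the same holds for every Borel set $B'\subset\R^{j-1}$. The rectangles $B'\times B$ determine measures on $\R^j$, so the induction is complete.

For $j=N$ we obtain $\nu_D=0$ for all $D$. Now \eqref{FT} with $F=\fa^*$ shows that $Df$ vanishes on $A$.
\end{proof}

\subsection{Proof of Theorem \ref{CH}}
Put $f_R=E([0,R])f$. Since $f_R\to f$ in $L^2(G)$, it suffices to show that $f_R=0$ for every $R$. By Lemma \ref{moment}, $f_R$ is flat wherever $f$ is flat. Part (b) now follows from Proposition \ref{big} after a left translation.

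For (a), recall that the gradient of a smooth function vanishes almost everywhere on its zero set. By iteration, the function is flat at almost every point of that set. So in either case we may assume that $f_R$ is flat at $e$.

If $G$ is metabelian, Proposition \ref{propag} shows that $f_R$ is flat on $[G,G]$. Otherwise $r=4$, and the same proposition shows that $f_R$ is flat on $\exp(\R Y\oplus\g_3\oplus\g_4)$ for every nonzero $Y\in\g_2$. These subgroups cover $[G,G]$. In both cases Proposition \ref{big} gives $f_R=0$. \qed

\begin{rem}
In step $r$ the left side of \eqref{expo} becomes $1/w+1/(r-w)$. For $r\geq5$ and $2\leq w\leq r-2$ this is less than $1$, and the resulting tail bound is too weak for the moment problem. This is why the argument for non-metabelian groups stops at step four.
\end{rem}

\section{Ingham's theorem on stratified groups}

\subsection{Construction of compactly supported functions}
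We transfer Ingham's function from $\R$ to $G$ by finite propagation speed, as in \cite{CGT}.

\begin{lem}\label{phi}
Let $\Theta\geq0$ decrease to zero, with $\int_1^\infty\Theta(t)t^{-1}dt<\infty$, and let $a>0$. There is an even Schwartz function $\varphi$ with $\varphi(0)=1$, $\supp\widehat\varphi\subset[-a,a]$ and $|\varphi(t)|\leq Ce^{-|t|\Theta(|t|)}$.
\end{lem}

\begin{proof}
Take $g$ from Theorem \ref{ingh} and a nonzero even $g_0\in C_c^\infty(\R)$, both supported in $[-a/3,a/3]$. The entire function $\widehat g(t)\widehat g(-t)\widehat{g_0}(t)$ is even and not identically zero. Divide it by the first nonzero term of its Taylor series at $0$. By the Paley--Wiener theorem the quotient has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ingh-G}\textup{(a)}]
Let $f=K_\varphi$ with $\varphi$ as in Lemma \ref{phi}. This function is smooth, has integral $1$, and is supported in $\overline{B(e,a)}$ by \eqref{speed}. Moreover $\widehat f(\pi)^*\widehat f(\pi)=|\varphi|^2(\sqrt{H(\pi)})$, which gives \eqref{decay}.
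\end{proof}

\begin{proof}[Proof of Corollary \ref{DCG}]
If the series diverges, every member of the class satisfies \eqref{carl}, and Theorem \ref{CH}(a) applies.

Suppose that it converges. We may assume $M_0=1$. Put $N_{2m}=M_m$ and $N_{2m+1}=(M_mM_{m+1})^{1/2}$. This sequence is log convex, so $N_j^{1/j}$ is nondecreasing and $\sum N_j^{-1/j}<\infty$. Theorem \ref{DC} provides a nonzero compactly supported $g\in C\{N_j\}$, and then $t^{2m}|\widehat g(t)|\leq C^{m+1}M_m$. Let $\varphi(t)=\widehat g(t)\widehat g(-t)$. By \eqref{speed} and \eqref{planch}, $K_\varphi$ is nonzero and compactly supported, and
$$\|\cL^mK_\varphi\|_2^2\leq c_G\,(C^{m+1}M_m)^2\int_0^\infty|\widehat g(-t)|^2t^{Q-1}dt.$$
So $K_\varphi$ belongs to the class and is flat outside its support.
\end{proof}

\subsection{The uniqueness theorem}
We follow \cite{BGST1} in smoothing $f$ by a function of small support and in splitting the resulting integral at a power of $m$.

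\begin{lem}\label{int}
Let $\Theta\geq0$ be decreasing, with $\int_1^\infty\Theta(t)t^{-1}dt=\infty$. For $c,\gamma>0$ put
$$I_m^2=\int_0^\infty t^{4m+Q-1}e^{-2t\Theta(t)-2ct^\gamma}dt.$$
Then $\sum_{m\geq1}I_m^{-1/2m}=\infty$.
\end{lem}

\begin{proof}
We have $I_m\leq C\sup_{t>0}t^{2m}e^{-t\Theta(t)-ct^\gamma/2}$. Let $b=2/\gamma$ and let $m$ be large. For $t\geq m^b$,
$$2m\log t\leq2t^{\gamma/2}\log t\leq ct^\gamma/2,$$
so the expression under the supremum is at most $1$. For $t\leq m^b$ it is at most
$$t^{2m}e^{-t\Theta(m^b)}\leq\big(2m/\Theta(m^b)\big)^{2m}.$$
Thus $I_m^{-1/2m}\geq c'\Theta(m^b)/m$ for large $m$. The series diverges by the integral test, since $\int_1^\infty\Theta(s^b)s^{-1}ds=b^{-1}\int_1^\infty\Theta(t)t^{-1}dt$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ingh-G}\textup{(b)} and \textup{(c)}]
Lemma \ref{phi}, applied to $(1+t)^{-1/2}$ with $a=1$, gives an even Schwartz function $\varphi$ with $\varphi(0)=1$, $\supp\widehat\varphi\subset[-1,1]$ and $|\varphi(t)|\leq Ce^{-\sqrt{|t|}}$. Put
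$$f_\varepsilon=f*K_{\varphi(\varepsilon\,\cdot)}.$$
Then $f_\varepsilon\in\cD$, and $f_\varepsilon\to f$ in $L^1(G)$ as $\varepsilon\to0$. By \eqref{decay}, every bounded operator $S$ satisfies
$$\|\widehat f(\pi)S\|_{HS}^2\leq C\,\big\|e^{-\Theta(\sqrt{H(\pi)})\sqrt{H(\pi)}}S\big\|_{HS}^2.$$
Take $S=H(\pi)^m\varphi(\varepsilon\sqrt{H(\pi)})$. The Plancherel formula and \eqref{planch} give
\begin{equation}\label{feps}
\|\cL^mf_\varepsilon\|_2^2\leq C\int_0^\infty t^{4m+Q-1}e^{-2t\Theta(t)-2\sqrt{\varepsilon t}}\,dt,
\end{equation}
with $C$ independent of $m$ and $\varepsilon$. By Lemma \ref{int}, each $f_\varepsilon$ satisfies \eqref{carl}.

Suppose that $f$ vanishes on $B(x_0,2a)$. By \eqref{speed}, $f_\varepsilon$ vanishes on $B(x_0,a)$ for $\varepsilon<a$. Theorem \ref{CH}(b) gives $f_\varepsilon=0$ for these $\varepsilon$, and so $f=0$. This proves (b).

Under the hypothesis of (c) we have $2t\Theta(t)\geq t\Theta(t)+t^{1-\beta}-C$ for all $t\geq0$. The right side of \eqref{feps} is then bounded uniformly in $\varepsilon$. Letting $\varepsilon\to0$, we find that $f\in\cD$ and
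$$\|\cL^mf\|_2^2\leq C\int_0^\infty t^{4m+Q-1}e^{-t\Theta(t)-t^{1-\beta}}\,dt.$$
Lemma \ref{int}, applied to $\Theta/2$, shows that $f$ satisfies \eqref{carl}. Now Theorem \ref{CH}(a) completes the proof.
\end{proof}

\section{A flat harmonic function}

In this section we prove Theorem \ref{flat}. Superposing the dilates of a separated solution is a standard way to disprove analytic hypoellipticity; see \cite{C2}. To obtain flatness we superpose along \emph{two} rays of complex dilations, against a weight whose moments all vanish, as in Stieltjes' example of an indeterminate moment problem. This requires a separated solution that is under control on both rays.

\subsection{An ordinary differential equation}
The form of $\psi$ below, a polynomial times the exponential of a polynomial, is the one used for quasi-exactly solvable potentials \cite{Tu}.

\begin{lem}\label{ode}
There are an entire function $\psi$ and polynomials
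$$p_j(x)=\sum_{k=0}^7a_{jk}x^k,\qquad1\leq j\leq5,$$
with the following properties:
\begin{enumerate}
\item[(i)] $\psi''=(p_1^2+\dots+p_5^2)\psi$ and $\psi(0)=2$;
\item[(ii)] $\psi$ and each of its derivatives are bounded on $\R\cup i\R$;
\item[(iii)] $a_{jk}$ is real for odd $k$, $a_{j2}=a_{j4}=a_{j6}=0$, and $a_{j1}\neq0$ for some $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let
$$P=x^2-2x+2,\qquad S=x^5+2x^4-4x^2-8x-8,$$
so that $PS=x^7-2x^5-16$ and $(P')^2=4(P-1)$. For a constant $\kappa>0$ to be fixed below, put
$$q=\kappa PS-\tfrac14P',\qquad\psi(x)=P(x)\exp\Big(-\int_0^xq\Big).$$
Then $\psi(0)=2$. The leading term of $\int_0^xq$ is $\kappa x^8/8$, and $x^8=|x|^8$ on both axes. This gives (ii).

We have $P''-2qP'=(2-2\kappa SP')P$. Hence $\psi''=V\psi$, where $V=q^2-q'+2-2\kappa SP'$. Since
$$q'=\kappa(7x^6-10x^4)-\tfrac12,\qquad\tfrac12SP'=x^6+x^5-2x^4-4x^3-4x^2+8,$$
we obtain
$$V=q^2-\kappa\,(11x^6+4x^5-18x^4-16x^3-16x^2+32)+\tfrac52.$$
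Put $h(s)=s^2(s-2)$. Then
$$q=x\big(\kappa h(x^2)-\tfrac12\big)+\tfrac12-16\kappa.$$
Separating even and odd powers, we get
\begin{equation}\label{split}
V(x)=V(0)+x^2W(x^2)+xW_1(x^2),
\end{equation}
where $W_1$ is a real polynomial of degree at most $3$ and
\begin{align*}
W(s)&=\big(\kappa h(s)-\tfrac12\big)^2+\kappa(16+18s-11s^2)\\
&=\kappa\big(\kappa h(s)^2+k(s)\big)+\tfrac14,\qquad k(s)=16+18s-9s^2-s^3.
\end{align*}
The zeros of $h$ are $0$ and $2$, and $k(0)=16$, $k(2)=8$. So $-k/h^2$ tends to $-\infty$ at these two points and to $0$ at infinity, and it is therefore bounded above. Fix $\kappa>0$ larger than its supremum. Then $W>0$ on the whole real line.

As $W$ has degree $6$, the polynomial $W-\varepsilon(1+s^2+s^4+s^6)$ is nonnegative on $\R$ for small $\varepsilon>0$. It is thus a sum of two squares of real polynomials of degree at most $3$. Consequently $W$ is the value of a positive definite quadratic form at $(1,s,s^2,s^3)$. Diagonalising this form, we get
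$$W=e_1^2+e_2^2+e_3^2+e_4^2,$$
where $e_1,\dots,e_4$ is a basis of the real polynomials of degree at most $3$. Expand $W_1=2\sum_{j=1}^4c_je_j$, and choose $c_5\in\C$ with $c_5^2=V(0)-\sum_{j=1}^4c_j^2$. Define
$$p_j(x)=xe_j(x^2)+c_j\quad(1\leq j\leq4),\qquad p_5=c_5.$$
By \eqref{split}, $V=\sum_jp_j^2$, which is (i). Since the $e_j$ form a basis, not all of the numbers $a_{j1}=e_j(0)$ vanish. The rest of (iii) is clear.
\end{proof}

\subsection{The group}
Let $G=\R^{41}$, with coordinates $x$ and $t=(t_{jk})$, where $1\leq j\leq5$ and $0\leq k\leq7$. Define
$$(x,t)(x',t')=(x+x',t''),\qquad t''_{jk}=t_{jk}+\sum_{l=0}^k\binom klx^{k-l}t'_{jl}.$$
By the binomial theorem, the matrices $\big(\binom klx^{k-l}\big)_{k,l}$ form a one parameter group. So $G$ is a semidirect product $\R^{40}\rtimes\R$, and in particular it is metabelian. A basis of left invariant vector fields is
$$X=\partial_x,\qquad T_{jl}=\sum_{k=l}^7\binom klx^{k-l}\partial_{t_{jk}}.$$
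The only nonzero brackets are $[X,T_{jl}]=(l+1)T_{j,l+1}$ for $l\leq6$. Thus $G$ is stratified of step eight, with $\g_1$ spanned by $X,T_{10},\dots,T_{50}$. We take
$$\cL=-X^2-\sum_{j=1}^5T_{j0}^2.$$

\subsection{Proof of Theorem \ref{flat}}
For $\rho\in\C$ put
$$u_\rho(x,t)=\psi(\rho x)\exp\Big(i\sum_{j,k}a_{jk}\rho^{k+1}t_{jk}\Big).$$
Then $T_{j0}u_\rho=i\rho\,p_j(\rho x)u_\rho$, so Lemma \ref{ode}(i) gives $\cL u_\rho=0$.

Let $\Gamma$ be the boundary of the first quadrant, running from $i\infty$ through $0$ to $+\infty$. For $\rho\in\Gamma$ the number $\rho^2$ is real. By Lemma \ref{ode}(iii), $a_{jk}\rho^{k+1}$ is then real for all $k\geq1$. Together with Lemma \ref{ode}(ii), this gives for every multi-index $\alpha$
\begin{equation}\label{growth}
|\partial^\alpha u_\rho(x,t)|\leq C_\alpha(1+|\rho|)^{8|\alpha|}\exp\Big(C|\rho|\sum_j|t_{j0}|\Big),\qquad\rho\in\Gamma.
\end{equation}

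Let $w(\rho)=\exp\big(-(e^{-i\pi/4}\rho)^{3/2}\big)$, with the principal branch of the power. This function is holomorphic in the open first quadrant and continuous on its closure, where
$$|w(\rho)|\leq\exp\big(-\cos(3\pi/8)\,|\rho|^{3/2}\big).$$
Define
$$U(x,t)=\int_\Gamma u_\rho(x,t)\,w(\rho)\,d\rho.$$
By \eqref{growth} we may differentiate under the integral sign. Hence $U\in C^\infty(G)$ and $\cL U=0$.

For each $\alpha$, the value $\partial^\alpha u_\rho(0,0)$ is a constant multiple of $\rho^m$ for some integer $m\geq0$. By Cauchy's theorem in the quadrant, $\int_\Gamma\rho^mw(\rho)\,d\rho=0$. So $U$ is flat at the identity.

It remains to see that $U\neq0$. Choose $j$ with $a_{j1}\neq0$, and restrict $U$ to the line on which $t_{j1}=s$ and all other coordinates vanish. The substitution $\sigma=\rho^2$ maps $\Gamma$ bijectively onto $\R$. Writing $\sqrt\sigma$ for the square root lying on $\Gamma$, we find that the restriction equals
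$$2\int_\Gamma e^{ia_{j1}\rho^2s}\,w(\rho)\,d\rho=\int_{-\infty}^\infty e^{ia_{j1}\sigma s}\,\frac{w(\sqrt\sigma)}{\sqrt\sigma}\,d\sigma.$$
This is the Fourier transform of a nonzero integrable function, so it does not vanish identically. \qed

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Mathematical Notes \textbf{29}, Princeton University Press, 1982.

\bibitem{BGST1} S. Bagchi, P. Ganguly, J. Sarkar and S. Thangavelu, On theorems of Chernoff and Ingham on the Heisenberg group, arXiv:2009.14230 (2020).

\bibitem{BGST2} S. Bagchi, P. Ganguly, J. Sarkar and S. Thangavelu, An analogue of Ingham's theorem on the Heisenberg group, \emph{Math. Ann.} \textbf{387} (2023); arXiv:2204.10017.

\bibitem{Ba} H. Bahouri, Non prolongement unique des solutions d'op\'erateurs ``somme de carr\'es'', \emph{Ann. Inst. Fourier} \textbf{36} (1986), no. 4, 137--155.

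\bibitem{BP} M. Bhowmik and S. Pradhan, Uniqueness results for quasi-analytic functions on compact Lie groups and homogeneous spaces, arXiv:2606.04524 (2026).

\bibitem{BPR} M. Bhowmik, S. Pusti and S. K. Ray, Theorems of Ingham and Chernoff on Riemannian symmetric spaces of noncompact type, \emph{J. Funct. Anal.} \textbf{279} (2020), no. 11.

\bibitem{BRS} M. Bhowmik, S. K. Ray and S. Sen, Around theorems of Ingham-type regarding decay of Fourier transform on $\R^n$, $\mathbb T^n$ and two step nilpotent Lie groups, \emph{Bull. Sci. Math.} \textbf{155} (2019), 33--73.

\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} \textbf{19} (1969), no. 1, 277--304.

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, \emph{J. Differential Geom.} \textbf{17} (1982), 15--53.

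\bibitem{Ch} P. R. Chernoff, Quasi-analytic vectors and quasi-analytic functions, \emph{Bull. Amer. Math. Soc.} \textbf{81} (1975), 637--646.

\bibitem{C1} M. Christ, $L^p$ bounds for spectral multipliers on nilpotent groups, \emph{Trans. Amer. Math. Soc.} \textbf{328} (1991), 73--81.

\bibitem{C2} M. Christ, Certain sums of squares of vector fields fail to be analytic hypoelliptic, \emph{Comm. Partial Differential Equations} \textbf{16} (1991), 1695--1707.

\bibitem{FR} V. Fischer and M. Ruzhansky, \emph{Quantization on nilpotent Lie groups}, Progress in Mathematics \textbf{314}, Birkh\"auser, 2016.

\bibitem{GMT} P. Ganguly, R. Manna and S. Thangavelu, On a theorem of Chernoff on rank one Riemannian symmetric spaces, \emph{J. Funct. Anal.} \textbf{282} (2022), no. 5, 109351.

\bibitem{GT} P. Ganguly and S. Thangavelu, Analogues of theorems of Chernoff and Ingham on the Heisenberg group, \emph{J. Anal. Math.} \textbf{149} (2023); arXiv:2106.02704.

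\bibitem{Ga} N. Garofalo, A note on monotonicity and Bochner formulas in Carnot groups, arXiv:2204.13073 (2022).

\bibitem{GR} N. Garofalo and K. Rotz, Properties of a frequency of Almgren type for harmonic functions in Carnot groups, \emph{Calc. Var. Partial Differential Equations} \textbf{54} (2015), 2197--2238; see also arXiv:1212.6061.

\bibitem{Ho} L. H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} \textbf{119} (1967), 147--171.

\bibitem{Hu} A. Hulanicki, A functional calculus for Rockland operators on nilpotent Lie groups, \emph{Studia Math.} \textbf{78} (1984), 253--266.

\bibitem{I} A. E. Ingham, A note on Fourier transforms, \emph{J. London Math. Soc.} \textbf{9} (1934), 29--32.

\bibitem{JL} D. Jerison and G. Lebeau, Nodal sets of sums of eigenfunctions, in \emph{Harmonic analysis and partial differential equations}, University of Chicago Press, 1999, 223--239.

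\bibitem{Me} R. Melrose, Propagation for the wave group of a positive subelliptic second-order differential operator, in \emph{Hyperbolic equations and related topics}, Academic Press, 1986, 181--192.

\bibitem{Ru} W. Rudin, \emph{Real and complex analysis}, 3rd edition, McGraw-Hill, 1987.

\bibitem{Sa} R. P. Sarkar, Quasi-analytic $L^p$-functions on Riemannian symmetric spaces of noncompact type, a theorem of Chernoff, arXiv:2112.00477 (2021).

\bibitem{Tu} A. V. Turbiner, Quasi-exactly-solvable problems and $sl(2)$ algebra, \emph{Comm. Math. Phys.} \textbf{118} (1988), 467--474.

\bibitem{VSC} N. Th. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and geometry on groups}, Cambridge Tracts in Mathematics \textbf{100}, Cambridge University Press, 1992.

\end{thebibliography}
\end{document}
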